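\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb,mathrsfs}

\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OOO}{\mathscr{O}}
\newcommand{\DDD}{\mathscr{D}}
\newcommand{\EEE}{\mathscr{E}}
\newcommand{\FFF}{\mathscr{F}}
\newcommand{\GGG}{\mathscr{G}}
\newcommand{\TTT}{\mathscr{T}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\qQ}{\operatorname{q\QQ}}
\newcommand{\qq}{\sim_{\QQ}}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{case}[equation]{}

\renewcommand{\theenumi}{\roman{enumi}}

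\title[Fano varieties of large index or large degree]
{Gorenstein Fano varieties of large Fano index or large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider $\QQ$-factorial Fano varieties of Picard number one with
canonical Gorenstein singularities, in any dimension $n\ge4$, whose Fano
index or degree exceeds roughly half of the largest possible value. For the
index there is only one such variety, a weighted projective space. For the
degree, each of them is a deformation of a weighted projective space from an
explicit series, and non-toric varieties occur.
\end{abstract}
\maketitle

\section{Introduction}
Let $X$ be an $n$-dimensional complex Fano variety with log terminal
singularities. Its two basic invariants are the \textit{degree} $(-K_X)^n$
and the \textit{Fano index}
\[
\qQ(X):=\max\{q\in\ZZ\mid -K_X\qq qA \text{ for a Weil divisor } A\}.
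\]
Among smooth varieties, $\PP^n$ is the only one of maximal index \cite{KO}.
For singular threefolds this role is taken over by weighted projective
spaces.

\begin{theorem}[\cite{Suzuki}, \cite{P10}, \cite{P05}]
Let $X$ be a Fano threefold.
\begin{enumerate}
\item
If $X$ is terminal and $\QQ$-factorial of Picard number one, then
$\qQ(X)\le19$. The two largest values, $19$ and $17$, are attained only by
$\PP(3,4,5,7)$ and $\PP(2,3,5,7)$.
\item
If $X$ is canonical and Gorenstein, then its degree is at most $72$. This
value is attained only by $\PP(1,1,1,3)$ and $\PP(1,1,4,6)$.
\end{enumerate}
\end{theorem}

For all canonical Fano threefolds the sharp bound on the index is $66$
\cite{JL}. In the Gorenstein case there is a more precise result, which we
will use.

\begin{theorem}[\cite{Liu}]\label{th-liu}
The Fano index of a Fano threefold with canonical Gorenstein singularities,
of any Picard number, belongs to $\{1,\dots,22,24,30,42\}$.
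\end{theorem}

Prokhorov \cite{P10} suggested that Fano varieties with extremal invariants
should be quasihomogeneous. Beyond dimension three and outside the toric
setting, the closest result is the following theorem of Bie and Yu.

\begin{theorem}[\cite{BY}]\label{th-by}
A $\QQ$-factorial canonical Gorenstein Fano fourfold of Picard number one
and degree at least $3130$ is isomorphic to $\PP(1,1,12,28,42)$, and so has
degree $3528$.
\end{theorem}

The expected extremal examples in higher dimensions come from Sylvester's
sequence (see \cite{Nill}, \cite{Wang}). Put $t_0=1$, $s_i=t_{i-1}+1$ and
$t_i=s_1\cdots s_i$. Thus $s_i=2,3,7,43,\dots$ and $t_i=2,6,42,1806,\dots$,
and
\[
1/s_1+\dots+1/s_i=1-1/t_i.
\]
When the dimension $n$ is fixed, we write
\[
t:=t_{n-1},\qquad \tau:=t_{n-2},\qquad\text{so that}\quad t=\tau(\tau+1).
\]
For $m\ge1$ consider the weighted projective space
\[
P_{n,m}:=\PP\bigl(1,\ m,\ (m+1)t/s_1,\ \dots,\ (m+1)t/s_{n-1}\bigr).
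\]
It has index $(m+1)t$ and degree $(1+1/m)t^2$. It is Gorenstein exactly when
$m$ divides $t$. For $m=t$ we get
\[
S_n:=\PP(1,\ t_n/s_1,\ \dots,\ t_n/s_n),
\]
whose index and degree both equal $t_n$. Nill \cite{Nill} proved that for
$n\ge4$ the space $P_{n,1}$ has the largest degree among $\QQ$-factorial
Gorenstein \textit{toric} Fano varieties of Picard number one.

Our main theorem shows that these spaces govern essentially the whole upper
half of the range of both invariants, with no toric assumption.

\begin{theorem}\label{th-main}
Let $X$ be a $\QQ$-factorial Fano variety of dimension $n\ge4$ and Picard
number one with canonical Gorenstein singularities.
\begin{enumerate}
\item\label{main-index}
If $\qQ(X)>\frac12(\tau+1)^4$, then $X\simeq S_n$.
\item\label{main-degree}
If $(-K_X)^n>\tau^2(\tau+2)^2$, then $(-K_X)^n=(1+1/m)\,t^2$ for a divisor
$m\le\tau/2$ of $t^2$. The variety $X$ carries a pencil whose very general
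member is isomorphic to $S_{n-1}$. There is a flat projective family over
$\mathbb A^1$ with central fiber $P_{n,m}$ and all other fibers isomorphic
to $X$.
\item\label{main-explicit}
In \eqref{main-degree}, if $m=1$, then $X\simeq P_{n,1}$. If $m=s_i$ for
some $i$, put $h:=(1+1/m)t$. Then $X$ is a hypersurface of degree $h+1$ in
\[
\PP\bigl(1,\ 1,\ h,\ (h+1)/m,\ (h/s_l)_{1\le l\le n-1,\ l\ne i}\bigr).
\]
In both cases the vector group $\mathbb G_a^n$ acts on $X$ with a dense
orbit.
\end{enumerate}
\end{theorem}

\begin{corollary}
For $X$ as above, $\qQ(X)\le t_n$, with equality only for $S_n$. The three
largest degrees are $2t^2$, $\frac32t^2$ and $\frac43t^2$, and every $X$ of
one of these degrees is quasihomogeneous.
\end{corollary}

In dimension four we obtain the following strengthening of
Theorem~\ref{th-by}.

\begin{corollary}
Let $n=4$. If $\qQ(X)>1200$, then $X\simeq\PP(1,42,258,602,903)$. If
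$(-K_X)^4>2304$, then $X$ is one of
\[
\begin{array}{ll}
\PP(1,1,12,28,42),&(-K_X)^4=3528,\\
X_{64}\subset\PP(1,1,9,21,32,63),&(-K_X)^4=2646,\\
X_{57}\subset\PP(1,1,8,19,28,56),&(-K_X)^4=2352.
\end{array}
\]
\end{corollary}

Both thresholds in Theorem~\ref{th-main} are asymptotic to half of the
corresponding maximum. The threshold in \eqref{main-degree} is sharp, and
the one in \eqref{main-index} is asymptotically sharp. At least $2^{n-2}-1$
different degrees occur in \eqref{main-degree}, and non-toric varieties
appear already at the second largest one. See \S\ref{sect-examples} for
these examples. We do not determine the second largest index exactly, and we
do not treat non-Gorenstein varieties or higher Picard number.

The proof starts from the jet estimate of Lyu and Zhang \cite{LZ}, which Bie
and Yu \cite{BY} extended to unstable tangent sheaves. We apply it on the
cone over $X$ and along leaves of foliations, where it holds with constant
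one. It follows that the slopes of the tangent sheaf satisfy the
product-sum inequalities known for lattice simplices \cite{AKN}, and
Soundararajan's argument \cite{Sou} brings in Sylvester's sequence. In our
range this produces a pencil on $X$. Two further ideas are taken from the
fourfold case in \cite{BY}: a member of the pencil is again a Gorenstein
Fano variety, and a section ring of $X$ can be computed from it. We turn
them into an induction on the dimension, which is closed by an argument with
a numerical semigroup.

\section{Preliminaries, the jet estimate and its applications}
\subsection*{Notation}
The induction requires non-closed fields. A variety $X$ over a countable
subfield $k\subset\CC$ is called \textit{admissible} if $X_\CC$ is a
canonical Gorenstein Fano variety of dimension $n\ge2$ and
$\dim\Cl(X)\otimes\QQ=1$. The varieties of Theorem~\ref{th-main} are
admissible over any countable field of definition.

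From now on $X$ is admissible. All geometry takes place on $X_\CC$, which we
also denote by $X$. Put
\[
H:=-K_X,\qquad V:=H^n.
\]
Every divisor defined over $k$ is $\QQ$-linearly equivalent to a multiple of
$H$. Degrees of subvarieties are taken with respect to $H$, so they are
integers. For a divisor $E$ over $X$, we denote its discrepancy by $a_E$ and
its coefficient in the pull-back of a $\QQ$-Cartier divisor $D$ by
$\ord_E(D)$.

\begin{case}\textbf{Slopes.}
Sheaves are considered up to subsets of codimension two. Put
$\nu(\GGG):=c_1(\GGG)\cdot H^{n-1}/V$. The \textit{slopes} of a torsion free
sheaf are the numbers $\nu/\rk$ of its Harder--Narasimhan factors, listed in
decreasing order, each repeated according to the rank. The sum of the first
$l$ slopes does not increase on passing to a subsheaf. Tensor products and
symmetric powers of semistable sheaves are semistable \cite{HL}. We denote
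the slopes of the tangent sheaf $\TTT$ by
\[
\lambda_1\ge\dots\ge\lambda_n,\qquad \textstyle\sum\lambda_i=1.
\]
The Harder--Narasimhan filtration of $\TTT$ is defined over $k$.

Let $H\qq qA$ with $A$ a Weil divisor. Let $Y$ be the $\CC^*$-bundle over
$X_{\mathrm{reg}}$ with algebra of functions $\bigoplus_{i\in\ZZ}\OOO(iA)$.
The invariant vector fields on $Y$ form the Atiyah extension
\begin{equation}\label{eq-atiyah}
0\longrightarrow\OOO_X\longrightarrow\EEE\longrightarrow\TTT
\longrightarrow0,
\end{equation}
in which $\OOO_X$ is generated by the Euler field.
\end{case}

For positive numbers $\alpha_1,\dots,\alpha_l$, let $J_\alpha(r)$ be the sum
of the $r$ smallest members of the family
$(\sum c_i\alpha_i)_{c\in\ZZ_{\ge0}^l}$. Counting lattice points in a
simplex gives
\begin{equation}\label{eq-J}
\frac{J_\alpha(r)}{r}\sim
\frac{l}{l+1}\,(l!\,r\,\alpha_1\cdots\alpha_l)^{1/l}
\qquad(r\to\infty).
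\end{equation}

\begin{lemma}[cf. \cite{LZ}, \cite{BY}]\label{lemma-jets}
Let $\GGG\subset\EEE$ be a subsheaf closed under the Lie bracket, with
positive slopes $\alpha_1,\dots,\alpha_l$. Suppose that sections
$f_i\in H^0(X,d_iA)$, $1\le i\le r$, are linearly independent on the leaf of
$\GGG$ through a general point of $Y$. Then $\sum d_i/q\ge J_\alpha(r)$.
\end{lemma}

\begin{proof}
Let $\DDD_e$ be the left $\OOO_X$-module of differential operators generated
by products of at most $e$ local sections of $\GGG$. Then
$\DDD_e/\DDD_{e-1}$ is a quotient of $\Sym^e\GGG$. The $\OOO_X$-linear map
\[
\DDD_e\longrightarrow\textstyle\bigoplus_i\OOO_X(d_iA),\qquad
P\longmapsto(Pf_1,\dots,Pf_r),
\]
is generically surjective for $e\gg0$. Otherwise a non-trivial linear
combination of the $f_i$ would vanish to infinite order along the leaf. So
its image $\mathscr Q$ has rank $r$, and $\nu(\mathscr Q)\le\sum d_i/q$.

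The sheaves $\Sym^e\GGG$ have filtrations with semistable factors, whose
slopes are the numbers $\sum c_i\alpha_i$ with $\sum c_i=e$. Hence
$\mathscr Q$ is filtered by quotients of these factors, and
$\nu(\mathscr Q)\ge J_\alpha(r)$.
\end{proof}

\begin{proposition}\label{prop-volume}
\begin{enumerate}
\item\label{vol-T}
\textup{(\cite[Theorem 3.2]{BY})} If $\lambda_n>0$, then
$V\le(1+1/n)^n/(\lambda_1\cdots\lambda_n)$.
\item\label{vol-E}
If the slopes $\mu_1,\dots,\mu_{n+1}$ of $\EEE$ are positive, then
$qV\le1/(\mu_1\cdots\mu_{n+1})$.
\item\label{vol-leaf}
Let $\FFF\subset\TTT$ be a subsheaf closed under the bracket, with positive
slopes $\alpha_1,\dots,\alpha_l$ and algebraic leaves, where $l\le n$.
Suppose that $\FFF$ is tangent to every component of a member of $|bH|$ for
some $b>0$. Then the closure $F$ of a general leaf has degree at most
$1/(\alpha_1\cdots\alpha_l)$.
\end{enumerate}
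\end{proposition}

\begin{proof}
(i) Repeat the proof of Lemma~\ref{lemma-jets} for a basis of $H^0(X,dH)$,
using differential operators on $\OOO_X(dH)$. Their graded pieces are the
$\Sym^e\TTT$, so $d\ge J_\lambda(r)/r$ with $r\sim Vd^n/n!$. Now use
\eqref{eq-J}.

(ii) Apply the lemma to $\GGG=\EEE$ and a homogeneous basis of
$\bigoplus_{i\le qd}H^0(X,iA)$. Here $r\sim qVd^{n+1}/(n+1)!$, and the
average of the $d_i/q$ is asymptotic to $\frac{n+1}{n+2}d$. Use \eqref{eq-J}
again.

(iii) Take $A=H$, and let $g\in H^0(X,bH)$ define the given divisor. By
tangency, any lift to $\EEE$ of a local section of $\FFF$ sends $g$ into
$\OOO_X\cdot g$. So there is a unique lift which kills $g$. These lifts form
a subsheaf $\GGG\simeq\FFF$ closed under the bracket.

Filter $H^0(F,dbH)$ by the images of $g^{d-i}H^0(X,ibH)$, $0\le i\le d$,
where $d\gg0$. Choose an adapted basis $g^{d-i_j}f_j$ with
$f_j\in H^0(X,i_jbH)$. On a general leaf of $\GGG$ over $F$ the function $g$
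is a non-zero constant, so the $f_j$ are linearly independent there. Their
number is asymptotic to $(H^l\cdot F)(db)^l/l!$, and their average degree to
$\frac{l}{l+1}db$. The lemma and \eqref{eq-J} give the assertion.
\end{proof}

The next lemma concerns the boundary of a log leaf in the sense of
\cite{AD}. Inequalities of this kind are used in \cite{BY}. We include a
proof.

\begin{lemma}\label{lemma-boundary}
Let $\FFF\subset\TTT$ be a saturated foliation of rank $l$, $0<l<n$, with
algebraic leaves, defined over $k$. Let $f\colon W\to X$ be a resolution on
which the leaves are the general fibers $F$ of a morphism
$\pi\colon W\to C$. For an $f$-exceptional prime divisor $E$ put
$d_E:=(f^*H)^{l-1}\cdot E\cdot F\in\ZZ_{\ge0}$. Then
\[
\nu(\TTT/\FFF)\,\bigl((f^*H)^l\cdot F\bigr)\ \ge\ \sum_E(1+a_E)\,d_E\ \ge\ 1.
\]
\end{lemma}

\begin{proof}
If the strict transform of a $\QQ$-Cartier divisor $D$ on $X$ is
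$\pi$-vertical, then
\begin{equation}\label{eq-vertical}
f^*D\cdot(f^*H)^{l-1}\cdot F=\sum\ord_E(D)\,d_E.
\end{equation}
There is such a divisor which is non-zero, effective and defined over $k$,
hence ample. So some $d_E$ is positive, which is the second inequality.

Let $\varphi_1,\dots,\varphi_{n-l}$ be a transcendence basis of $\CC(C)$.
Put $\omega:=d\varphi_1\wedge\dots\wedge d\varphi_{n-l}$ and
$D:=-\dv_X(\omega)$. Then $D$ represents $c_1(\TTT/\FFF)$, so
$D\qq\nu(\TTT/\FFF)H$. Its strict transform is vertical by generic
smoothness. By \eqref{eq-vertical} it remains to show that
$\ord_E(D)\ge1+a_E$ whenever $d_E>0$.

For such $E$ the map $(\pi,f)\colon E\to C\times X$ is generically finite.
Let $p\in E$ be a general point and let $\sigma$ be a local equation of $E$.
There are functions $g_1,\dots,g_{l-1}$, regular at $f(p)\in X$, such that
$(\varphi,g,\sigma)$ are coordinates at $p$. Put
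\[
\omega':=\omega\wedge dg_1\wedge\dots\wedge dg_{l-1},\qquad
K:=\dv_X(\omega'\wedge d\sigma),\qquad
\theta:=\partial/\partial\sigma.
\]
Then $\ord_E(K)=-a_E$. Contracting $\omega'\wedge d\sigma$ with $\theta$
gives $\pm\omega'$, whose poles near $f(p)$ are bounded by $D$. Hence
$\theta$ is a section of $\TTT(D+K)$ near $f(p)$. We must show that
$\gamma:=\ord_E(D+K)\ge1$.

Suppose that $\gamma<1$. Near $f(p)$ write $b(D+K)=\dv(\psi)$ with $b>0$,
and let $X'$ be the normalization of this neighborhood in
$\CC(X)(\psi^{1/b})$. This cover is \'etale in codimension one, so
$\theta':=\psi^{1/b}\theta$ is a regular vector field on $X'$.

On the corresponding cover of $W$, take a general point of a divisor $E'$
over $E$. There we have analytic coordinates $(\eta,\rho)$ with
$\eta=(\varphi,g)$ and $\rho^e=\sigma$, and
\[
\theta'=(\text{unit})\cdot\rho^{\,e\gamma+1-e}\,\partial/\partial\rho.
\]
The exponent is a non-positive integer. So
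$\partial/\partial\rho=(\partial T/\partial\rho)\,\theta'$ for a holomorphic
function $T(\eta,\rho)$ with $T(\eta,0)=0$. By uniqueness for ordinary
differential equations, the image of $(\eta,\rho)$ in $X'$ is obtained from
the image of $(\eta,0)$ by the flow of $\theta'$ in time $T(\eta,\rho)$.
The image of $E'$ has dimension at most $n-2$. Therefore the map to $X'$ has
rank at most $n-1$, although it is generically finite. This is a
contradiction.
\end{proof}

\section{Computations with slopes}

\begin{lemma}[cf. \cite{Sou}]\label{lemma-major}
Let $\alpha_1\ge\dots\ge\alpha_l>0$ and $\alpha_1',\dots,\alpha_l'>0$.
Suppose that $\sum_{i\le j}\alpha_i\le\sum_{i\le j}\alpha_i'$ for all $j<l$,
and that $\sum_{i\le l}\alpha_i\ge\sum_{i\le l}\alpha_i'$. Then
$\prod\alpha_i\ge\prod\alpha_i'$.
\end{lemma}

\begin{proof}
All tails $\sum_{i\ge j}(\alpha_i'-\alpha_i)$ are non-positive, and the
numbers $1/\alpha_i$ are positive and non-decreasing. Abel summation gives
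\[
\sum\log(\alpha_i'/\alpha_i)\le\sum(\alpha_i'-\alpha_i)/\alpha_i\le0.
\qedhere
\]
\end{proof}

When we apply this lemma, we say that we \textit{compare} $\alpha$ with
$\alpha'$.

\begin{proposition}\label{prop-slopes}
We have $\lambda_n>0$, and every proper term of the Harder--Narasimhan
filtration of $\TTT$ is a foliation with algebraic leaves. Moreover,
\begin{equation}\label{eq-sylvester}
\lambda_1+\dots+\lambda_l\le1-1/t_l\qquad(1\le l\le n-1).
\end{equation}
\end{proposition}

\begin{proof}
Let $\FFF$ be a term of rank $l<n$ with $\lambda_l>0$. The bracket
$\wedge^2\FFF\to\TTT/\FFF$ vanishes because $2\lambda_l>\lambda_{l+1}$. The
restriction of $\FFF$ to a general complete intersection curve of large
degree is ample. So the leaves are algebraic by the Bogomolov--McQuillan
theorem \cite{KST}.

A general union of leaves of codimension one, defined over $k$, has a
multiple in some $|bH|$. So Proposition~\ref{prop-volume}\eqref{vol-leaf}
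applies. Together with Lemma~\ref{lemma-boundary} it gives
\begin{equation}\label{eq-ps}
\lambda_1\cdots\lambda_l\le\lambda_{l+1}+\dots+\lambda_n.
\end{equation}
In particular $\lambda_{l+1}>0$. Since $\lambda_1>0$, all slopes are
positive by induction. If $\lambda_l=\lambda_{l+1}$, then \eqref{eq-ps} is
trivial. Thus it holds for every $l<n$.

Suppose that \eqref{eq-sylvester} first fails at $l$. Comparing
$(\lambda_1,\dots,\lambda_l)$ with $(1/s_1,\dots,1/s_l)$, we get
$\lambda_1\cdots\lambda_l\ge1/t_l>\lambda_{l+1}+\dots+\lambda_n$. This
contradicts \eqref{eq-ps}.
\end{proof}

\begin{proposition}\label{prop-degree-one}
Let $X$ be as in Theorem~\textup{\ref{th-main}}, and suppose that
$q:=\qQ(X)>t(t+4)/2$. Then $V=q$, and $X$ contains a prime divisor of degree
one.
\end{proposition}

\begin{proof}
Write $H\qq qA$. Then $A$ generates $\Cl(X)$ modulo torsion, and $V=qd$ for
the positive integer $d:=H^{n-1}\cdot A$. Let $\mu_1,\dots,\mu_{n+1}$ be the
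slopes of $\EEE$. Their sum is $1$. By \eqref{eq-atiyah} and the positivity
of the $\lambda_i$,
\[
\mu_1+\dots+\mu_l\le\lambda_1+\dots+\lambda_l\qquad(l\le n).
\]
Hence $\mu_n+\mu_{n+1}\ge\lambda_n\ge1/t$ and $\mu_{n+1}\ge0$.

If $\mu_{n+1}=0$, then $\EEE$ has a subsheaf of rank $n$ with $\nu=1$. It
maps isomorphically onto $\TTT$, so $\OOO(A)$ has a connection on
$X_{\mathrm{reg}}$. This is impossible, since $A$ has positive degree on a
complete curve in $X_{\mathrm{reg}}$. So $\mu_{n+1}>0$, and
Proposition~\ref{prop-volume}\eqref{vol-E} reads
\begin{equation}\label{eq-q}
q^2d\le1/(\mu_1\cdots\mu_{n+1}).
\end{equation}

If $\mu_{n+1}\ge\frac1{2t}$, compare $\mu$ with
$(\frac1{s_1},\dots,\frac1{s_{n-1}},\frac1{2t},\frac1{2t})$. Then
$q^2\le4t^3$, which is false because $q>t^2/2$ and $t\ge42$.

So $\mu_{n+1}<\frac1{2t}<\mu_n$. The last Harder--Narasimhan factor of
$\EEE$ has rank one and $c_1\qq wA$, where $w=q\mu_{n+1}$ is a positive
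integer. This factor is not a quotient of $\TTT$, because
$\mu_{n+1}<\lambda_n$. Hence the Euler field gives a non-zero section of it,
and there is an effective divisor $B\qq wA$, of degree $dw$.

Now compare $(\mu_1,\dots,\mu_n)$ with
$(\frac1{s_1},\dots,\frac1{s_{n-1}},\frac1t-\frac wq)$. Then \eqref{eq-q}
becomes
\[
dw\,(q-wt)\le t^2.
\]
Since $wt<q/2$, we have $dw<2t^2/q<4$. If $dw=2$ or $3$, then
$q\le t^2/(dw)+wt\le t(t+4)/2$, contrary to the assumption. Therefore
$d=w=1$.
\end{proof}

\section{Construction of a pencil}\label{sect-pencil}

\begin{case}\label{setup}
In this section $X$ is admissible and satisfies one of two conditions:
\begin{itemize}
\item[(D)]
$n\ge4$ and $V>\tau^2(\tau+2)^2$;
\item[(I)]
$n\ge3$, $V>\frac12(\tau+1)^4$, and $X$ contains a prime divisor $B$ of
degree one defined over $k$.
\end{itemize}
In case (I) we have $H\qq VB$.
\end{case}

\begin{lemma}\label{lemma-break}
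$\lambda_n<\frac1{2\tau}<\lambda_{n-1}$.
\end{lemma}

\begin{proof}
By \eqref{eq-sylvester}, $\lambda_{n-1}+\lambda_n\ge1/\tau$. So it suffices
to exclude $\lambda_n\ge\frac1{2\tau}$. Assume this inequality.

In case (D), compare $\lambda$ with
$(\frac1{s_1},\dots,\frac1{s_{n-2}},\frac1{2\tau},\frac1{2\tau})$. By
Proposition~\ref{prop-volume}\eqref{vol-T}, $V\le4(1+1/n)^n\tau^3$. This is
less than $2110$ for $n=4$, and less than $11\tau^3<\tau^4$ for $n\ge5$. Both
bounds contradict (D).

In case (I), consider the subsheaf of vector fields tangent to $B$. It has
rank $n$ and $\nu=1-1/V$, so its last slope is at least
$\frac1{2\tau}-\frac1V>0$. Compare its slopes with
$(\frac1{s_1},\dots,\frac1{s_{n-2}},\frac1{2\tau},\frac1{2\tau}-\frac1V)$.
Proposition~\ref{prop-volume}\eqref{vol-leaf} with $l=n$ gives
$V\le4\tau^3+2\tau$. This contradicts (I) for $\tau=2$, for $\tau=6$ and for
$\tau\ge42$.
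\end{proof}

\begin{case}\textbf{Notation.}
By the lemma, the Harder--Narasimhan filtration of $\TTT$ has a term $\FFF$
of rank $n-1$. Take $W$, $\pi\colon W\to C$ and $F$ as in
Lemma~\ref{lemma-boundary}. The curve $C$ is defined over $k$, and it is
rational over $\CC$ because $H^1(W,\OOO_W)=0$. So the images of the fibers
of $\pi$ form a pencil on $X$. Let $M=f(F)$ be a very general member, and
let $Z$ be the base locus. Put
\[
v:=H^{n-1}\cdot M,\qquad N:=\lambda_nv,\qquad\beta:=H^{n-2}\cdot M^2.
\]
A multiple of $M$ is linearly equivalent to a divisor defined over $k$.
Hence $M\qq(v/V)H$ and $\beta=v^2/V$. It follows that $Z$ is non-empty of
pure codimension two.
\end{case}

\begin{lemma}\label{lemma-N}
We have $1\le N<2$ and $v<\tau(\tau+2)$. In case \textup{(I)} the divisor
$vB$ is a member of the pencil, and $V\le v(v+1)$.
\end{lemma}

\begin{proof}
Lemma~\ref{lemma-boundary} gives $N\ge1$. Compare
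$(\lambda_1,\dots,\lambda_{n-1})$ with
$(\frac1{s_1},\dots,\frac1{s_{n-2}},\frac1\tau-\lambda_n)$. By
Proposition~\ref{prop-volume}\eqref{vol-leaf},
$v(1/\tau-\lambda_n)\le\tau$, that is,
\begin{equation}\label{eq-v}
v\le\tau(\tau+N).
\end{equation}
Since $N<v/(2\tau)$, this also gives $N<\tau$.

In case (I), take a rational function $\psi$ with divisor $b(vB-M)$, $b>0$.
Since $\FFF$ is tangent to $M$, the rule $\xi\mapsto\xi(\psi)/\psi$ defines
a map $\FFF\to\OOO_X(B)$. It is zero because $\lambda_{n-1}>1/V$. So $\psi$
comes from $C$, and some member of the pencil is a multiple of $B$.
Comparing degrees, this member is $vB$.

Let $\varphi$ be a coordinate on $C$ with pole at $M$. The form $d\varphi$
has a double pole along $M$. It vanishes to order $e-1$ along any component
of multiplicity $e$ of another member. As
$c_1(\TTT/\FFF)=-\dv_X(d\varphi)$, we get $\lambda_nV\le2v$, and
$\lambda_nV\le v+1$ in case (I). Thus
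\[
V\le 2v^2/N\quad\text{in case (D)},\qquad
V\le v(v+1)/N\quad\text{in case (I)}.
\]
Substitute \eqref{eq-v}. The resulting bounds decrease in $N$ for
$0<N\le\tau$. At $N=2$ they equal $\tau^2(\tau+2)^2$ and
$\frac12\tau(\tau+2)(\tau+1)^2$. So $N<2$ by \ref{setup}, and then
$v<\tau(\tau+2)$ by \eqref{eq-v}.
\end{proof}

\begin{proposition}\label{prop-member}
\begin{enumerate}
\item
The base locus $Z$ is irreducible of degree one. For some $m\ge1$, a general
transversal slice of $(X,M)$ along $Z$ is the quotient of $\CC^2$ and a
coordinate axis by the action $\frac1{m+1}(1,-1)$. Moreover,
\begin{equation}\label{eq-V}
V=(1+1/m)\,v^2.
\end{equation}
\item
The variety $M$ is admissible over a countable field $k'\supset k$, and
$-K_M\sim H|_M$. Thus $M$ has anticanonical degree $v$ and contains the
prime divisor $Z$ of degree one.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Since $N<2$, Lemma~\ref{lemma-boundary} shows that there is exactly one
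$E$ with $d_E>0$, and that $d_E=1$ and $a_E=0$. Each component of $Z$ is
dominated by a divisor on $F$. This divisor lies in the fixed part of the
pulled back pencil, hence in $E\cap F$. So $Z$ is irreducible of degree one,
and over its generic point $E\cap F\to Z$ is an isomorphism.

Cut $X$ by $n-2$ general very ample divisors. We get a surface $\Sigma$ with
Du Val singularities. Over a point $P\in\Sigma\cap Z$, the strict transform
of $M\cap\Sigma$ meets the exceptional locus once, transversally, on a curve
of discrepancy zero. The point of intersection moves with $M$. So $P$ is
singular, and on the minimal resolution $M\cap\Sigma$ meets a single
$(-2)$-curve $\Gamma$ transversally at a general point. By
\eqref{eq-vertical}, $\beta=\ord_E(M)$. This is the diagonal entry of the
inverse Cartan matrix of $P$ at the vertex $\Gamma$.

We claim that $P$ has type $A_m$ and that $\Gamma$ is an end of the chain.
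In case (D) we have $\beta=v^2/V<1$ by Lemma~\ref{lemma-N}. The claim
follows, since all other diagonal entries are at least $1$.

In case (I), let $\delta$ be the order of the local class group of
$P\in\Sigma$. By \eqref{eq-vertical}, $\ord_E(B)=v/V$. Hence
\[
\delta\ge V/v=v/\beta>(\tau+1)^2/2>4,
\]
and $P$ has type $A_{\delta-1}$. If $\Gamma$ is not an end, then
$\beta\ge2-4/\delta\ge2-4\beta/v$. Since $v\le(\tau+1)^2-2$, this gives
\[
V=v^2/\beta\le v(v+4)/2<(\tau+1)^4/2,
\]
a contradiction. The claim is proved. It gives the stated local form, and
$\beta=m/(m+1)$, which is \eqref{eq-V}.

(ii) The divisor $M$ is Cohen--Macaulay \cite[Corollary 5.25]{KM}. It is
normal outside $Z$ by Bertini's theorem, and smooth at the generic point of
$Z$ by (i). So it is normal. We have
\[
K_F=K_W|_F=-f^*H|_F+\textstyle\sum a_{E'}E'|_F.
\]
The last sum is effective. It is exceptional over $M$, because $a_E=0$ and
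$d_{E'}=0$ for $E'\ne E$. Hence $K_M\sim-H|_M$, and $M$ is canonical.

Being very general, $M$ is defined over $k':=k(C)\subset\CC$, and
$M\setminus Z$ is the generic fiber of $X\setminus Z\to C$. The class group
of this fiber is a quotient of $\Cl(X)$ in which an ample class vanishes. So
it is a torsion group, and $Z$ spans $\Cl(M)\otimes\QQ$ over $k'$.
\end{proof}

For a Weil divisor $D$ on $X$ put $R(D):=\bigoplus_{i\ge0}H^0(X,iD)$.

\begin{lemma}\label{lemma-ring}
Let $D$ be a Weil divisor such that $bD$ is a member of the pencil different
from $M$. Let $z\in R(D)_b$ be the equation of $M$. Then $j:=m/b$ is an
integer, and
\[
R(D)/(z)\simeq\bigoplus_{i\ge0}
H^0\Bigl(M,\ \Bigl\lfloor\frac{ij}{m+1}\Bigr\rfloor Z\Bigr).
\]
\end{lemma}

\begin{proof}
We have $D\cap M=Z$ and $D|_M=\frac{\beta}{b}Z=\frac{j}{m+1}Z$. The number
$j$ is an integer because $(m+1)D$ is Cartier on the transversal slice.

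The sheaves $\OOO_X(iD-M)\subset\OOO_X(iD)$ are Cohen--Macaulay
\cite[Corollary 5.25]{KM}. So their quotient is a reflexive sheaf of rank
one on $M$. It equals $\OOO_M$ outside $Z$. In the local model of
Proposition~\ref{prop-member}, the semi-invariant functions on $\CC^2$
restrict onto those on the axis. Hence the quotient is
$\OOO_M(\lfloor ij/(m+1)\rfloor Z)$.

Finally, $iD-M-K_X$ is ample for $i\ge0$, since $v<V$. So $H^1(X,iD-M)=0$ by
Kawamata--Viehweg vanishing.
\end{proof}

\section{Case $\qQ(X)>\frac12(\tau+1)^4$}

Put $b_2:=5$, $b_3:=30$, and $b_n:=\frac12(t_{n-2}+1)^4$ for $n\ge4$.

\begin{lemma}\label{lemma-descent}
In both cases of \textup{\ref{setup}} we have $v>b_{n-1}$.
\end{lemma}

\begin{proof}
In case (I) we have $v(v+1)>\frac12(\tau+1)^4$ by Lemma~\ref{lemma-N}. In
case (D) we have $2v^2>\tau^2(\tau+2)^2$ by \eqref{eq-V}. So $v\ge6$ for
$n=3$, and $v\ge34$ for $n=4$. For $n\ge5$ we get $v>\tau^2/\sqrt2$, while
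\[
b_{n-1}=\tfrac12(1+1/t_{n-3})^2\tau^2\le\tfrac{49}{72}\tau^2<\tau^2/\sqrt2.
\qedhere
\]
\end{proof}

\begin{proposition}\label{prop-induction}
Let $X$ be admissible of dimension $n\ge2$, with a prime divisor $B$ of
degree one defined over $k$. If $V>b_n$, then $X\simeq S_n$, and $B$ is the
zero locus of the coordinate of weight one.
\end{proposition}

\begin{proof}
Let $n=2$. Then $B^2=1/V$, so $V$ divides the least common multiple of the
orders of the local class groups. The Du Val points of $X$ have total rank
at most $9-V\le3$. Hence $V=6$, and they have type $A_1+A_2$. So
$X\simeq\PP(1,2,3)$ \cite{MZ}, which contains only one curve of degree one.

Let $n\ge3$. Since $H\qq VB$ and $\qQ(X)$ divides $V$, we have $\qQ(X)=V$.
For $n=3$, Theorem~\ref{th-liu} now gives $V=42>\frac12\cdot3^4$. So
condition (I) holds for all $n\ge3$. By Proposition~\ref{prop-member},
Lemma~\ref{lemma-descent} and induction, $M\simeq S_{n-1}$ and $v=t$.
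Moreover, $M\setminus Z$ is an affine space with coordinates
$\xi_1,\dots,\xi_{n-1}$, and
\begin{equation}\label{eq-basis}
H^0(M,cZ)=\bigl\langle\,\xi^a\ \big|\ |a|\le c\,\bigr\rangle,
\qquad\text{where } |a|:=\sum a_l\,t/s_l.
\end{equation}

Apply Lemma~\ref{lemma-ring} with $D=B$ and $b=t$, and put $R:=R(B)$. Then
$m=jt$. By \eqref{eq-V}, $V=t^2+t/j$, so $j$ divides $t$. The degree $i$
part of $R/(z)$ is spanned by the $\xi^a$ with $i\ge|a|t+|a|/j$.

Let $u\in R_1$ be the equation of $B$. Then $R/(u,z)$ has a basis indexed by
the exponents $a$, in degrees $|a|t+\lceil|a|/j\rceil$. The ring $R/(u)$ is
a domain because $B$ is prime, and $z$ is a non-zero element of degree $t$
in it. So the set of degrees in which $R/(u)$ is non-zero is
\[
\Lambda=\bigl\{\,|a|t+\lceil|a|/j\rceil+et\ \big|\
a\in\ZZ_{\ge0}^{n-1},\ e\in\ZZ_{\ge0}\,\bigr\},
\]
and this set is closed under addition.

Suppose that $j>1$. The numbers $t/s_l$ have no common factor, so one of
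them, say $w=t/s_l$, is not divisible by $j$. Since $n\ge3$, we have
$w\ge2$, and hence $w/j<\lceil w/j\rceil<w$. So $c:=s_l\lceil w/j\rceil$
satisfies
\[
t/j<c<t.
\]
The number $wt+\lceil w/j\rceil$ lies in $\Lambda$. So does its $s_l$-fold
multiple $t^2+c$. Write $t^2+c=|a|t+\lceil|a|/j\rceil+et$. Then $|a|\le t$,
so $0\le\lceil|a|/j\rceil\le t/j<c<t$. But $\lceil|a|/j\rceil\equiv c$ modulo
$t$, a contradiction.

Therefore $j=1$. Now $R/(z)$ is a polynomial ring with generators $u$ and
$x_1,\dots,x_{n-1}$, where $\deg x_l=(t+1)t/s_l=t_n/s_l$. The domain $R$ has
dimension $n+1$ and is generated by $z$ and lifts of these $n$ elements. So
it is a polynomial ring. Since $\deg z=t=t_n/s_n$, we get $X\simeq S_n$.
\end{proof}

\begin{case}\textbf{Proof of \eqref{main-index} of Theorem~\ref{th-main}.}
We have $\frac12(\tau+1)^4>t(t+4)/2$. By Proposition~\ref{prop-degree-one},
$X$ contains a prime divisor of degree one, and $V=\qQ(X)>b_n$. Enlarge $k$
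so that this divisor is defined over $k$, and apply
Proposition~\ref{prop-induction}.\qed
\end{case}

\section{Case $(-K_X)^n>\tau^2(\tau+2)^2$}

\begin{case}\textbf{Proof of \eqref{main-degree} of Theorem~\ref{th-main}.}
We are in case (D). By Proposition~\ref{prop-member},
Lemma~\ref{lemma-descent} and Proposition~\ref{prop-induction}, we have
$M\simeq S_{n-1}$ and $v=t$. So $V=(1+1/m)t^2$ by \eqref{eq-V}. Since $V$ is
an integer, $m$ divides $t^2$. Condition (D) means that
$m<(\tau+1)^2/(2\tau+3)$, that is, $m\le\tau/2$.

Let $D$ be another member of the pencil, and put $R:=R(D)$. Apply
Lemma~\ref{lemma-ring} with $b=1$. By \eqref{eq-basis}, the degree $i$ part
of $R/(z)$ is spanned by the $\xi^a$ with $(m+1)|a|\le im$. In other words,
$R/(z)$ is an $m$-th Veronese subring:
\begin{equation}\label{eq-veronese}
R/(z)\simeq\CC[u,x_1,\dots,x_{n-1}]^{(m)},
\end{equation}
where $\deg u=1$ and $\deg x_l=(m+1)t/s_l$.

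Consider the graded algebra
$R[\varepsilon,z/\varepsilon]\subset R[\varepsilon,\varepsilon^{-1}]$, where
$\deg\varepsilon=0$. It is flat over $\CC[\varepsilon]$. Its fibers over
$\varepsilon\ne0$ are isomorphic to $R$, and its fiber over $0$ is the
polynomial ring $(R/(z))[z]$. By \eqref{eq-veronese}, the latter is the
$m$-th Veronese subring of the coordinate ring of $P_{n,m}$. Taking
$\operatorname{Proj}$ gives the required family.\qed
\end{case}

\begin{case}\textbf{Proof of \eqref{main-explicit} of
Theorem~\ref{th-main}.}
If $m=1$, then $R/(z)$ is a polynomial ring. Hence so is $R$, and
$X\simeq P_{n,1}$. The translations of the affine chart given by a coordinate
of weight one extend to $X$.

Let $m=s_i$. Then $m$ divides $t/s_l$ for $l\ne i$. Also $t/s_i\equiv-1$
modulo $m$, because $\sum t/s_l=t-1$. So the ring \eqref{eq-veronese} is
generated by
\[
x=u^m,\qquad w=x_i^m,\qquad y=ux_i,\qquad x_l\quad(l\ne i),
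\]
with the single relation $xw=y^m$. In the grading of $R$ these generators
have degrees $1$, $h$, $(h+1)/m$ and $h/s_l$.

Thus $R$ is generated by their lifts and $z$, with one relation $xw=y^m+zg$
of degree $h+1$. Replacing $x$ by $x+cz$ removes the term $zw$. A change of
$w$ then removes the remaining terms divisible by $x$. So $X$ is given by
\begin{equation}\label{eq-hyp}
xw=G\bigl(y,z,(x_l)_{l\ne i}\bigr),\qquad G\equiv y^m \bmod z.
\end{equation}

Add to each of the $n$ variables $y$, $z$, $x_l$ a constant multiple of the
power of $x$ of the same degree. This changes $G$ by a multiple of $x$, which
is compensated by a unique change of $w$. We obtain an action of
$\mathbb G_a^n$ on $X$ which is transitive on $\{x\ne0\}$.\qed
\end{case}

\section{Examples}\label{sect-examples}

\begin{case}\textbf{The thresholds.}
The weighted projective space
\[
\PP\bigl(2,\ t/2,\ (t/2+2)t/s_1,\ \dots,\ (t/2+2)t/s_{n-1}\bigr)
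\]
is well formed and Gorenstein, of index $t(t+4)/2$. So the second largest
index lies between $t(t+4)/2$ and $\frac12(\tau+1)^4$. The ratio of these
two numbers tends to $1$ as $n$ grows.

Put $c:=\tau(\tau+2)$. The space $\PP(1,1,\tau,c/s_1,\dots,c/s_{n-2})$ is
Gorenstein of degree $c^2$. This number is not of the form $(1+1/m)t^2$ with
$m$ an integer. So the strict inequality in
Theorem~\ref{th-main}\eqref{main-degree} cannot be weakened.

Every proper divisor $m$ of $\tau$ occurs in
Theorem~\ref{th-main}\eqref{main-degree}, with $X=P_{n,m}$. There are at
least $2^{n-2}-1$ such divisors.
\end{case}

\begin{case}\label{ex-nontoric}\textbf{Non-toric varieties.}
Let $m=s_i$ with $i\le n-1$. Define $X$ by \eqref{eq-hyp} with $G$
irreducible, for instance $G=y^m+zx_l^{s_l}$ with $l\ne i$. The affine cone
over $X$ has singularities of type $cA$, so it is canonical. It is factorial,
because $x$ is a prime element and inverting $x$ gives a localized polynomial
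ring. The group $\CC^*$ acts on it freely in codimension one.

Hence $X$ is log terminal, $\Cl(X)=\ZZ$, and adjunction gives
$\OOO_X(-K_X)=\OOO_X(h)$. All weights except that of $y$ divide $h$, and $X$
does not contain the coordinate point of $y$. So $K_X$ is Cartier, and $X$ is
a canonical Gorenstein Fano variety of degree $ht=(1+1/m)t^2$. It is not
toric, since its Cox ring is not a polynomial ring.
\end{case}

\begin{case}\textbf{The number $m$ need not divide $t$.}
Let $n\ge6$ be even. Then $t/2\equiv1$ modulo $4$. Put $h:=5t/2$, so that
$e:=(h+1)/2$ is odd. Consider
\[
X=\{xw=y^2+z^e\}\subset\PP\bigl(1,\ 2,\ h,\ e,\ h/s_2,\ \dots,\
h/s_{n-1}\bigr),
\]
where $x$, $z$, $w$, $y$ are the first four coordinates. At a point of $X$
where all coordinates other than $y$ and $z$ vanish, both $y$ and $z$ are
non-zero, and their weights are coprime. All other weights divide $h$.

As in \ref{ex-nontoric}, it follows that $X$ is a canonical Gorenstein Fano
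variety with $\Cl(X)=\ZZ$. Its degree is $\frac54t^2$, so $m=4$. Thus $X$ is
Gorenstein although its toric degeneration $P_{n,4}$ is not.
\end{case}

\end{document}
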